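\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\HH}{\mathbb H}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\sfH}{\mathsf H}
\newcommand{\sfM}{\mathsf M}
\newcommand{\w}{{\mathrm w}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
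\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\pfstep}[1]{\smallskip\noindent$\bullet$\ \underline{\textit{#1}}}

\begin{document}

\title[Born--Infeld fields on Kerr]{Born--Infeld fields on subextremal Kerr black holes: global existence and convergence to charged stationary states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove small data global existence for the Maxwell--Born--Infeld system on the exterior of every subextremal Kerr black hole. The data need not have any symmetry, and their electric and magnetic charges need not vanish. We construct a two-parameter family of stationary solutions and show that each small solution converges to the member of this family which has the same charges. Global existence was previously known for uncharged data on the Schwarzschild spacetime, by work of Pasqualotto, who raised the questions of charge and of rotation.

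When the charge is nonzero, the characteristic metric of the system does not converge to the Kerr metric. The main step is therefore a top order estimate at the trapped set which requires the metric perturbation to be small, but not to decay in time.
\end{abstract}

\maketitle

\section{Introduction}

Fix $M>0$ and $|a|<M$. In Boyer--Lindquist coordinates, the Kerr metric is
\begin{equation}\label{EqKerr}
 g=-N^2\dd\ft^2+X(\dd\varphi-\omega\,\dd\ft)^2+\varrho^2\Bigl(\frac{\dd r^2}{\Delta_r}+\dd\theta^2\Bigr),\qquad
 N^2=\frac{\Delta_r\varrho^2}{\Xi},\quad X=\frac{\Xi\sin^2\theta}{\varrho^2},\quad \omega=\frac{2Mar}{\Xi},
\end{equation}
where $\Delta_r=r^2-2Mr+a^2$, $\varrho^2=r^2+a^2\cos^2\theta$, and $\Xi=(r^2+a^2)^2-a^2\Delta_r\sin^2\theta$. The event horizon lies at $r_+=M+\sqrt{M^2-a^2}$. Adding to $\ft,\varphi$ suitable functions of $r$ which vanish for $r\geq4M$, we obtain coordinates $t,\phi$ in which $g$ is smooth across the future event horizon, and for which $\dd t$ is timelike on $\{r\geq M\}$. We let $x\in\R^3$ have polar coordinates $(r,\theta,\phi)$.

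The \emph{Maxwell--Born--Infeld system} \cite{BI} for a real 2-form $F$ on this background reads
\begin{equation}\label{EqMBI}
 \dd F=0,\qquad \dd{*K(F)}=0,\qquad K(F):=\ell^{-1}(F-\mathsf p\,{*F}),
\end{equation}
where $\mathsf p=\frac14F_{\mu\nu}(*F)^{\mu\nu}$ and $\ell^2=1+\frac12F_{\mu\nu}F^{\mu\nu}-\mathsf p^2$. It is a quasilinear hyperbolic system, and $K(F)=F+\mathcal O(|F|^3)$. The magnetic and electric charges
\[
 Q=Q_m+iQ_e:=\frac1{4\pi}\int_{\Sph^2_{t,r}}\bigl(F+i\,{*K(F)}\bigr)
\]
do not depend on $t$ and $r$.

\subsection{Main results}

We first describe the final states.

\begin{thm}[Stationary solutions]\label{ThmStat}
For all sufficiently small $Q\in\C$, the system \eqref{EqMBI} has a smooth, stationary, axisymmetric solution $F_Q$ on $\{r\geq r_+\}$ with charge $Q$. It satisfies $|\pa_x^\alpha F_Q|\leq C_\alpha|Q|r^{-2-|\alpha|}$ for all $\alpha$.
\end{thm}

Here and below, tensors are measured by their components in the coordinates $(t,x)$, and $L^2$-norms refer to Lebesgue measure. We write $Z$ for the Lie derivative along any of $\pa_t$, $\pa_{x^i}$, $\Omega_{ij}=x^i\pa_{x^j}-x^j\pa_{x^i}$, and $Z^{\leq k}u$ for the collection of all such derivatives of $u$ of order at most $k$. The notation $\pa^{\leq k}u$ involves $\pa_t,\pa_{x^i}$ only. An \emph{initial datum} is a smooth spacetime 2-form $F_0$ along $\Sigma=\{t=0,\ r\geq r_+\}$ such that the pullbacks of $F_0$ and $*K(F_0)$ to $\Sigma$ are closed. We put
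\[
 \|F_0\|_k:=\sum_{|\alpha|+|\gamma|\leq k}\|\pa_x^\alpha\Omega^\gamma F_0\|_{L^2(\Sigma)}.
\]
Since $r^{-2}\in L^2(\Sigma)$, these norms allow for nonzero charge.

\begin{thm}[Global existence and asymptotic stability]\label{ThmMain}
Let $|a|<M$. For every sufficiently large odd integer $s$, there exist $\eps,C>0$ with the following property. Let $F_0$ be an initial datum with $\|F_0\|_{s+2}\leq\eps$, and let $Q$ be its charge. Then \eqref{EqMBI} has a unique smooth solution $F$ on $\{t\geq0,\ r\geq r_+\}$ with datum $F_0$. The difference $f=F-F_Q$ satisfies
\begin{equation}\label{EqMain}
 \sup_{t\geq0}\|Z^{\leq s-1}f(t)\|_{L^2(r\geq r_+)}+\|r^{-\frac34}\pa^{\leq1}Z^{\leq s-1}f\|_{L^2(t\geq0,\,r\geq r_+)}\leq C\|F_0-F_Q\|_{s+2},
\end{equation}
and $\|\pa^{\leq s-4}f(t)\|_{L^\infty(r\geq r_+)}\to0$ as $t\to\infty$.
\end{thm}

\begin{rmk}[Comments on the statement]
\leavevmode
\begin{enumerate}
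\item \textit{Schwarzschild.} For $a=0$, our construction gives the familiar static fields
\[
 F_Q=Q_m\sin\theta\,\dd\theta\wedge\dd\varphi+Q_e(r^4+|Q|^2)^{-1/2}\,\dd r\wedge\dd\ft.
\]
For $Q\neq0$, Theorem~\ref{ThmMain} is new also in this case.
\item \textit{Rigidity.} Every small stationary or time-periodic solution is one of the $F_Q$, and in particular is axisymmetric.
\item \textit{Scope.} The charge is small, since the data are. We impose no radial weights on the data, and we claim no pointwise rate of decay in time.
\end{enumerate}
\end{rmk}

On Minkowski space, small data global existence for \eqref{EqMBI} is due to Chae--Huh \cite{CH} and Speck \cite{Speck}. The closest earlier result is that of Pasqualotto \cite{Pas}. He treats the Schwarzschild spacetime and weighted data with vanishing charge, for which he also obtains polynomial decay rates. In \cite[\S1.1]{Pas}, he poses the problem of removing the assumption on the charge, as a model for the determination of the final state in black hole stability. In \cite[\S1.3]{Pas}, he states the expectation that his result extends to slowly rotating Kerr black holes. Theorem~\ref{ThmMain} establishes global existence and identifies the final state for all small data, in the full subextremal range.

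For the linear Maxwell equations on Kerr, convergence to the Coulomb field was proved by Andersson--Blue \cite{AB} when $|a|\ll M$; see Benomio--Teixeira da Costa \cite{BTC} for $|a|<M$. Scalar quasilinear equations were treated by Lindblad--Tohaneanu \cite{LT} for $|a|\ll M$, and by Dafermos--Holzegel--Rodnianski--Taylor \cite{DHRT} for $|a|<M$. Hintz \cite{HintzII} allows for tensorial equations with zero energy bound states, and solves a model equation whose nonlinearity vanishes on the bound state. In these nonlinear works, and in the proofs of the stability of the Kerr family \cite{HintzKerr,Szeftel}, the metric which governs the propagation of waves tends to a Kerr metric. For \eqref{EqMBI}, this metric is
\begin{equation}\label{Eqb}
 b_{\mu\nu}=g_{\mu\nu}+F_{\mu\alpha}F_\nu{}^\alpha,
\end{equation}
see \cite{Boillat}. Its limit differs from $g$ by a stationary term of size $|Q|^2$, and this term displaces the trapped set.

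\subsection{Elements of the proof}

We run a continuity argument for $f=F-F_Q$ in spacetime $L^2$-norms. As in \cite{DHRT,HintzII}, we combine a top order estimate that has a lower order error with a low order estimate that loses derivatives.

The low order estimate regards $f$ as a Maxwell field with source on exact Kerr. The source does not gain any decay in time over $f$, so we cannot afford the loss of decay caused by the Coulomb bound state. Conservation of charge, however, determines the amplitude of the bound state at each time. The linear input here is a result from the preprint \cite{HintzII}, stated as Theorem~\ref{ThmLin} below.

The top order estimate uses a wave equation for $f$ with metric $b$. Away from the trapped set, it rests on strict inequalities for the Kerr null-geodesic flow, which survive small perturbations. At the trapped set, we follow the strategy of Dyatlov \cite{DyGaps}, in the commutator form given by Hintz \cite{HintzTrap} for perturbations that decay in time. We observe that only the unstable manifold needs to be exactly invariant under the perturbed flow, and that it can be constructed forward in time without any decay. The estimate uses a fixed number of derivatives of the coefficients, and the one derivative that it loses only affects terms of order zero. No Nash--Moser iteration is therefore required.

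\subsection{Outline}

In \S\ref{SSys}, we derive the wave equation and recall the local theory. Theorem~\ref{ThmStat} is proved in \S\ref{SStat}. In \S\ref{SFar}, we set up the continuity argument and treat the region of large $r$. The low order and top order estimates occupy \S\ref{SLo} and \S\ref{SHi}. We prove Theorem~\ref{ThmMain} in \S\ref{SPf}.

\section{Structure of the system}\label{SSys}

All fields $F$ in this paper are pointwise small. The metric $g$ differs from the Minkowski metric $\eta$ by a symbol in $x$ of order $-1$, and from a spherically symmetric metric by a symbol of order $-2$. Thus $Zg$ is a symbol of order $-2$. We write $b^{\mu\nu}$ for the inverse of \eqref{Eqb}, and $\nabla$ for the Levi-Civita connection of $g$.

\begin{lemma}[Wave equation]\label{LemmaWave}
Let $\dd F=0$, and set $Y_\mu=b^{\alpha\beta}\nabla_\alpha F_{\beta\mu}$. Then $\nabla_\mu K(F)^{\mu\nu}=\ell\,b^{\nu\mu}Y_\mu$, and
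\begin{equation}\label{EqWaveF}
 b^{\alpha\beta}\nabla_\alpha\nabla_\beta F_{\mu\nu}=(\dd Y)_{\mu\nu}-(\nabla_\mu b^{\alpha\beta})\nabla_\alpha F_{\beta\nu}+(\nabla_\nu b^{\alpha\beta})\nabla_\alpha F_{\beta\mu}+(b^{-1}\cdot\mathrm{Riem}\cdot F)_{\mu\nu},
\end{equation}
where the last term is a sum of contractions.
\end{lemma}

\begin{proof}
The matrix $W=(g+F)^{-1}$ has symmetric part $b^{\mu\nu}$. Call its antisymmetric part $\Theta^{\mu\nu}$. Differentiating $\ell^2=\det(g^{-1}(g+F))$ with respect to $F$ gives $K^{\mu\nu}=-\ell\Theta^{\mu\nu}$. Since $\dd F=0$, we have $\frac12W^{\beta\alpha}\nabla_\mu F_{\alpha\beta}=\Theta^{\alpha\beta}\nabla_\alpha F_{\beta\mu}$, and hence
\[
 \nabla_\mu(\ell W^{\mu\nu})=\ell W^{\mu\nu}\bigl(\tfrac12W^{\beta\alpha}\nabla_\mu F_{\alpha\beta}-W^{\alpha\beta}\nabla_\alpha F_{\beta\mu}\bigr)=-\ell W^{\mu\nu}Y_\mu.
\]
Replacing $F$ by $-F$ transposes $W$ and reverses the sign of $Y$. Subtracting the two identities proves the first claim. For \eqref{EqWaveF}, apply $b^{\alpha\beta}\nabla_\alpha$ to $\nabla_\beta F_{\mu\nu}=\nabla_\mu F_{\beta\nu}-\nabla_\nu F_{\beta\mu}$.
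\end{proof}

If $V$ is $g$-null, then $i_VF$ is orthogonal to $V$, so $b(V,V)\geq0$. The causal cones of $b$ therefore lie inside those of $g$. The difference of two solutions of \eqref{EqMBI} satisfies, by \eqref{EqWaveF}, a linear wave equation with the metric $b$ of either one. Thus a small solution on $\{t\geq0,\ r\geq r_+\}$ is uniquely determined by its datum on $\Sigma$.

We recall the Hamiltonian form of the system \cite{Brenier,Speck}. Relative to a unit timelike vector, let $(E,B)$ and $(D,H)$ be the electric and magnetic parts of $F$ and $K(F)$. The map $F\mapsto(D,B)$ is a diffeomorphism near $0$, and
\begin{equation}\label{EqHam}
 E=\pa_D\mathfrak h,\qquad H=\pa_B\mathfrak h,\qquad \mathfrak h=\sqrt{1+|D|^2+|B|^2+|D\times B|^2}.
\end{equation}
Let $F_*$ be a small, closed, stationary 2-form on $\{r\geq M\}$ which is a symbol of order $-2$, and consider
\begin{equation}\label{EqForced}
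 \dd(F-F_*)=0,\qquad \dd{*\bigl(K(F)-K(F_*)\bigr)}=0.
\end{equation}
Let $\mathbf n$ be the normal to the level sets of $t$ with $\mathbf nt=1$. For each of the two forms $u$ in \eqref{EqForced}, pull back the equation $\mathcal L_{\mathbf n}u=\dd\,i_{\mathbf n}u$ to these level sets. This gives a first order system for $(D-D_*,B-B_*)$ which is symmetrized by the Hessian of $\mathfrak h$, and which transports the constraints along $\mathbf n$. All characteristics exit through $r=M$. The standard theory of symmetric hyperbolic systems thus solves \eqref{EqForced} locally in time, and up to $t=1$ for small data. The solution continues, with persistence of $Z$-regularity in $L^2$, as long as it remains small in $\mathcal C^1$.

\section{Stationary solutions; proof of Theorem~\ref{ThmStat}}\label{SStat}

\pfstep{Step 1. Reduction to two potentials.} Define $z\geq0$ by $r=M+\sqrt{M^2-a^2}\cosh z$. The last term of \eqref{EqKerr} becomes $\varrho^2(\dd z^2+\dd\theta^2)$. Let $\star$ be its Hodge star, with $\star\dd z=\dd\theta$. Put $\rho=N\sqrt X=\sqrt{\Delta_r}\sin\theta$, $e^0=N\dd\ft$, and $e^3=\sqrt X(\dd\varphi-\omega\dd\ft)$. We orient spacetime so that $*(\alpha\wedge e^3)=\star\alpha\wedge e^0$ for 1-forms $\alpha$ in $(z,\theta)$; the opposite choice only changes the sign of $Q_e$.

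Given $\Psi=\Psi_1+i\Psi_2$ depending on $(z,\theta)$, set $\mathsf G_{jk}=\delta_{jk}+X^{-1}g^{-1}(\dd\Psi_j,\dd\Psi_k)$, and let $\sfM=\sqrt{\det\mathsf G}\,\mathsf G^{-1}$ act on $\C=\R^2$. We claim that
\begin{equation}\label{EqAnsatz}
 F+i\,{*K(F)}=\dd\Psi\wedge(\dd\varphi-\omega\,\dd\ft)+i\rho X^{-1}({\star\sfM\,\dd\Psi})\wedge\dd\ft
\end{equation}
when $F$ is defined as the real part of the right hand side. Indeed, up to sign, $B$ and $D$ are here $X^{-1/2}{\star\dd\Psi_1}$ and $X^{-1/2}{\star\dd\Psi_2}$. Thus $\mathfrak h=\sqrt{\det\mathsf G}$, and \eqref{EqAnsatz} restates \eqref{EqHam}. The system \eqref{EqMBI} becomes
\begin{equation}\label{EqPsi}
 \dd\bigl(\rho X^{-1}{\star\sfM\,\dd\Psi}\bigr)+i\,\dd\omega\wedge\dd\Psi=0.
\end{equation}
We take $\Psi=-Q\cos\theta+w\sin^2\theta$, which has charge $Q$. With $\fa=\varrho^2/\Xi$ and
\[
 U=\frac{\pa_\theta\Psi}{\sin\theta}=Q+2w\cos\theta+\sin\theta\,\pa_\theta w,
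\]
we have $\mathsf G=I+\Xi^{-1}(\sin^2\theta\,\pa_zw\otimes\pa_zw+U\otimes U)$, and \eqref{EqPsi} reads
\begin{equation}\label{Eqw}
 \frac{\pa_z(\fa\sinh z\,\sfM\pa_zw)}{\fa\sinh z}+\frac{\pa_\theta(\fa\sfM U)}{\fa\sin\theta}+\frac i\fa\Bigl(U\pa_r\omega-\frac{4Ma^3r\sin^2\theta\cos\theta}{\Xi^2}\sqrt{\Delta_r}\,\pa_zw\Bigr)=0.
\end{equation}

Regard $w$ as a function on $\HH^2\times\Sph^4$ which depends only on the distances $z$ and $\theta$ from base points in the two factors. Then $r$, $\cos\theta$, $\sqrt{\Delta_r}\pa_z$, and $\sin\theta\,\pa_\theta$ are smooth, $\pa_zw\otimes\pa_zw$ is the Gram matrix of the $\HH^2$-gradients, and
\[
 (\sin\theta)^{-1}\pa_\theta U=(\Delta_{\Sph^4}-2)w.
\]
Expanding the second term of \eqref{Eqw} with these facts, we see that the left hand side is a smooth function of $Q$ and of the 2-jet of $w$, uniformly on $\HH^2\times\Sph^4$. It therefore defines a smooth map $\C\times\mathcal C^{2,1/2}\to\mathcal C^{0,1/2}$ of unweighted H\"older spaces of such functions.

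\pfstep{Step 2. The linearization.} The derivative in $w$ at $(Q,w)=(0,0)$ is
\[
 L=\Delta_{\HH^2\times\Sph^4}+\nabla_{\HH^2}\log\fa\cdot\nabla-2+L_1,
\]
where $L_1$ has order one and coefficients of size $\mathcal O(r^{-2})$. The operator $L-L_1$ is invertible, by the maximum principle and Schauder estimates, and $L_1$ is compact. So $L$ has index $0$.

For injectivity we use a linear version of Mazur's argument \cite{Mazur}. Let $Lw=0$ and $\Psi=w\sin^2\theta$. We use the operators of $\HH^2\times\Sph^2$, whose volume density is proportional to $\rho$, and define $\mathcal A$ by $\dd\omega=-2\rho X^{-1}{\star\mathcal A}$. Then
\[
 X\dv(X^{-1}\nabla\Psi)+2i\mathcal A\cdot\nabla\Psi=0,\qquad \dv(X^{-1}\mathcal A)=0,\qquad \Delta\log X=-4|\mathcal A|^2,
\]
the last identity being the vacuum equation $\mathrm{Ric}(\pa_\varphi,\pa_\varphi)=0$. For $\Phi=X^{-1/2}\Psi$, these give
\[
 (\nabla+i\mathcal A)^2\Phi=\bigl(|\mathcal A|^2+\tfrac14|\nabla\log X|^2\bigr)\Phi.
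\]
Hence $|\Phi|^2$ is subharmonic for $0<\theta<\pi$. Since $|\Phi|\lesssim r^{-1}\sin\theta$, we obtain $\Phi=0$.

\pfstep{Step 3. Conclusion.} The implicit function theorem solves \eqref{Eqw} for small $Q$. Interior Schauder estimates give $\|w\|_{\mathcal C^k}\leq C_k|Q|$ for all $k$. By Whitney's theorem on even functions, $w$ is smooth in $(r,\cos\theta)\in[r_+,\infty)\times[-1,1]$, and it is a symbol of order $0$ in $r$. The same holds for $U$ and $\sfM$. Now \eqref{EqAnsatz} equals
\[
 (\sin^2\theta\,\pa_rw\,\dd r+U\sin\theta\,\dd\theta)\wedge(\dd\varphi-\omega\,\dd\ft)+i\fa\sfM(\Delta_r\pa_rw\,\sin\theta\,\dd\theta-U\dd r)\wedge\dd\ft.
\]
This is smooth at the axis, and its components are symbols of order $-2$ and size $\mathcal O(|Q|)$. It is smooth up to the horizon since $\Delta_r\dd\ft$, $\dd r\wedge\dd\ft$, and $\dd\varphi-\omega\,\dd\ft$ are; for the last form, note that $\omega=a/(r^2+a^2)$ at $r=r_+$. \qed

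\section{Setup and estimates for large $r$}\label{SFar}

\subsection{The a priori assumptions}\label{SsSetup}

Write $F_Q-Q_m\sin\theta\,\dd\theta\wedge\dd\phi$ as the differential of a stationary 1-form, and extend this 1-form across the horizon. In this way we extend $F_Q$ to a closed stationary form on $\{r\geq M\}$ with the bounds of Theorem~\ref{ThmStat}. We study \eqref{EqForced} with $F_*=F_Q$, which is \eqref{EqMBI} in $r\geq r_+$.

Let $s=2n+1$ be large and $T\geq1$. Let $F=F_Q+f$ be a smooth solution on $\cM_T=[0,T]\times\{r\geq M\}$ which has charge $Q$ in $r\geq r_+$ and satisfies $Z^{\leq s+1}f\in\mathcal C([0,T];L^2)$. An unmarked norm $\|\cdot\|$ is the spacetime $L^2$-norm over $0\leq t\leq T$. Set
\begin{gather*}
 \cX=\sup_{t\leq T}\|Z^{\leq s-1}f(t)\|_{L^2}+\|r^{-\frac34}\pa^{\leq1}Z^{\leq s-1}f\|,\\
 \cN_k=\|r^{-\frac34}\pa^{\leq k}f\|,\qquad \cI=\|(Z^{\leq s+1}f)(0)\|_{L^2}.
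\end{gather*}
\emph{Until the end of \S\ref{SHi}, we assume that $|Q|+\cX\leq\delta$, where $\delta$ is small. Constants may depend on $s$, but not on $T$, $f$, $Q$, or $\delta$.} The weighted Sobolev inequality $r|u|\lesssim\|Z^{\leq3}u(t)\|_{L^2}$ gives
\begin{equation}\label{EqPw}
 |Z^{\leq s-4}F|+|Z^{\leq s-4}f|\lesssim\delta r^{-1}.
\end{equation}

We use two equations for $f$. With $P=K(F)-K(F_Q)-f$, the first is
\begin{equation}\label{EqMax}
 \dd f=0,\qquad \dd{*(f+P)}=0,\qquad \int_{\Sph^2_{t,r}}f=\int_{\Sph^2_{t,r}}{*(f+P)}=0.
\end{equation}
For the second, subtract the equations \eqref{EqWaveF} for $F$ and $F_Q$. In both cases $Y_\mu=\ell^{-1}b_{\mu\nu}J^\nu$, with the same current $J=\dv K(F_Q)$. We obtain
\begin{equation}\label{EqWave}
 \nabla^\mu\nabla_\mu f+(b^{\mu\nu}-g^{\mu\nu})\pa_\mu\pa_\nu f=\mathsf R(x)f+\mathsf C(x,\pa^{\leq2}F_Q,\pa^{\leq1}f)\,\pa^{\leq1}f.
\end{equation}
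Here $\mathsf R$ is a symbol of order $-2$. The function $\mathsf C$ is smooth, is a symbol of order $0$ in $x$, and vanishes quadratically at the origin of its remaining arguments.

In any derivative of a nonlinear term in \eqref{EqMax} or \eqref{EqWave}, there are at least three factors involving $F_Q$ or $f$. For the orders used below, all but the highest order factor involving $f$ are $\mathcal O(\delta r^{-1})$, by \eqref{EqPw} and Theorem~\ref{ThmStat}. Since also $Zg=\mathcal O(r^{-2})$, we get, for $|\alpha|\leq s-1$,
\begin{equation}\label{EqComm}
 |b^{\mu\nu}\pa_\mu\pa_\nu Z^\alpha f|+|\dd{*Z^\alpha f}|\lesssim r^{-2}|\pa^{\leq1}Z^{\leq|\alpha|}f|,\qquad |\pa^{\leq s}P|\lesssim\delta^2r^{-2}|\pa^{\leq s}f|.
\end{equation}
The first bound also holds with $\pa$ in place of $Z$ on both sides.

\subsection{The far region}

\begin{prop}[Reduction to a compact set]\label{PropFar}
For some fixed large $R_0$, we have
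\[
 \cX\lesssim\cI+\|\pa^{\leq s}f\|_{L^2(\cM_T\cap\{r\leq R_0\})}.
\]
\end{prop}

We use the local energy estimate for small perturbations of the flat wave operator; see Alinhac \cite{Alinhac} and Metcalfe--Sogge \cite{MS}. Let $\mathcal P=\gamma^{\mu\nu}\pa_\mu\pa_\nu+V_1^\mu\pa_\mu+V_0$ on $[0,T]\times\R^3$, with $\gamma$ real and scalar and $V_0,V_1$ matrix-valued, be equal to the flat operator for $|x|\leq1$. If
\[
 \la x\ra^{\frac12}|\gamma-\eta^{-1}|+\la x\ra^{\frac32}(|\pa\gamma|+|V_1|)+\la x\ra^{\frac52}|V_0|
\]
is bounded by a sufficiently small absolute constant, then, for $u$ of finite energy,
\begin{equation}\label{EqLE}
 \|\la x\ra^{-\frac34}\pa u\|+\|\la x\ra^{-\frac74}u\|\lesssim\|\pa u(0)\|_{L^2}+\|\la x\ra^{\frac34}\mathcal Pu\|.
\end{equation}
(The terms involving $V_0,V_1$ are absorbed into the left hand side.) Let $\chi_R=\chi(r/R)$ be a cutoff which equals $0$ for $r\leq R$ and $1$ for $r\geq2R$.

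\begin{proof}[Proof of Proposition~\ref{PropFar}]
Let $u$ be a 2-form supported in $r\geq R$. Contract its Maxwell stress-energy tensor with $2\pa_t+m(r)\pa_r$, where $m=1-r^{-1/2}$. For the flat metric, the bulk term is
\[
 \tfrac12m'|u_\perp|^2+\bigl(\tfrac mr-\tfrac12m'\bigr)|u_\parallel|^2\geq\tfrac14r^{-\frac32}|u|^2,
\]
where $u_\parallel$ and $u_\perp$ are the radial and tangential parts of the electric and magnetic fields. Passing to $g$ changes this by $\mathcal O(r^{-2})|u|^2$. For large $R$, we thus have
\[
 \sup_t\|u(t)\|_{L^2}+\|r^{-\frac34}u\|\lesssim\|u(0)\|_{L^2}+\|r^{\frac34}(\dd u,\dd{*u})\|.
\]
Apply this to $u=\chi_RZ^\alpha f$, $|\alpha|\leq s-1$. Apply also \eqref{EqLE} to the same $u$, with $\gamma=\chi_{R/2}b^{-1}+(1-\chi_{R/2})\eta^{-1}$. The constants do not depend on $R$. By \eqref{EqComm}, the source terms contribute $CR^{-1/2}\cX$, plus terms supported in $r\leq2R$. In $r\leq2R$, the supremum in $\cX$ is bounded using the fundamental theorem of calculus in $t$. Fix $R$ large, and put $R_0=2R$.
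\end{proof}

\section{The low order estimate}\label{SLo}

\begin{prop}[Low order estimate]\label{PropLo}
If $s$ is large enough, then $\cN_0\lesssim\cI+\delta^2\cN_s$.
\end{prop}

Let $\Box=-(\dd\dd^*+\dd^*\dd)$ be the wave operator of $g$ on 1-forms. Let $A_C$ be the Coulomb potential in Lorenz gauge: it is smooth and stationary on $\{r\geq M\}$, and $\int_{\Sph^2_{t,r}}{*\dd A_C}$ is a nonzero constant. The following result is the case $u=0$ of \cite[Proposition~14.8]{HintzII}, restricted to bounded $r$. It rests on the mode analysis of \cite{AHW}.

\begin{thm}[Linear 1-form waves on Kerr; Hintz]\label{ThmLin}
There exist $d\in\mathbb N$ and $\eps_0>0$ such that the following holds for every $R$. If the smooth 1-form $h$ is supported in $\{|t|\leq1,\ M\leq r\leq R\}$, then the forward solution of $\Box A=h$ can be written on $\{r\leq R\}$ as $A=c(t)A_C+\tilde A$, where $c$ and $\tilde A$ vanish for $t\leq-2$, and
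\[
 |c'(t)|+|\pa^{\leq1}\tilde A(t,x)|\leq C_R\la t\ra^{-1-\eps_0}\|h\|_{H^d}.
\]
\end{thm}

\begin{proof}[Proof of Proposition~\ref{PropLo}]
Let $s\geq d+5$ and $\mathcal B=\cI+\|r^{\frac34}\pa^{\leq d+5}P\|$. By \eqref{EqComm}, it suffices to prove $\cN_0\lesssim\mathcal B$.

\pfstep{Step 1. A potential.} The pullback of $f$ to $\{t=0\}$ is closed and has period zero. It thus extends to a closed form $\bar f$ on $\R^3$, with control of Sobolev norms. Take $A|_{t=0}$ to be the Euclidean Coulomb gauge potential of $\bar f$. Choose $\pa_tA|_{t=0}$ so that $\dd A=f$ and $\dd^*A=0$ at $t=0$. Then solve $\Box A=-\dd^*f=\dd^*P$ on $\cM_T$.

The function $\dd^*A$ solves the homogeneous wave equation. Its normal derivative at $t=0$ is the normal component of $\dd^*(f-\dd A)$, which involves only tangential derivatives and hence vanishes. So $\dd^*A=0$. Then $f-\dd A$ is a Maxwell field with zero data, and so $f=\dd A$. The Cauchy data satisfy
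\[
 \|\pa^{\leq d+1}\pa A(0)\|_{L^2}+\|r^{-1}A(0)\|_{L^2}\lesssim\mathcal B.
\]

\pfstep{Step 2. Localization of the source.} In components, $\Box=g^{\mu\nu}\pa_\mu\pa_\nu+\mathcal O(r^{-2})\pa+\mathcal O(r^{-3})$. Let $\Box'=\chi_R\Box+(1-\chi_R)\Box_\eta$. For fixed large $R$, the estimate \eqref{EqLE} applies to $\Box'$, also after commutation with $\pa^{\leq d+1}$. Solve $\Box'A'=\chi_R\Box A$ with the Cauchy data of $\chi_RA$. Then $A'$ is bounded by $C\mathcal B$ in $H^{d+1}(\cM_T\cap\{r\leq5R\})$. Set $A''=A-\chi_{2R}A'$. Its Cauchy data and its source
\[
 \Box A''=(1-\chi_{2R})\Box A-[\Box,\chi_{2R}]A'
\]
are supported in $r\leq4R$.

Let $\psi(t)$ vanish near $t=0$ and equal $1$ for $t\geq1$. By the energy estimate on $[0,1]$, the form $h=\Box(\psi A'')$ satisfies $\|h\|_{H^d(\cM_T)}\lesssim\mathcal B$, and it is supported in $r\leq5R$. Extend it beyond $t=T$ with the same properties. Decompose $h$ into pieces supported in time intervals of length $2$, apply Theorem~\ref{ThmLin} to each piece, and sum using Young's inequality. On $\cM_T\cap\{r\leq5R\}$, we find
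\[
 A=c(t)A_C+\tilde A,\qquad \|c'\|_{L^2(0,T)}+\|\tilde A\|_{H^1}\lesssim\mathcal B.
\]

\pfstep{Step 3. Use of the charge.} The last identity in \eqref{EqMax} gives
\[
 c(t)\int_{\Sph^2_{t,r}}{*\dd A_C}=-\int_{\Sph^2_{t,r}}{*\bigl(c'(t)\,\dd t\wedge A_C+\dd\tilde A+P\bigr)}.
\]
Taking the $L^2$-norm over $[0,T]_t\times[2M,3M]_r$ yields $\|c\|_{L^2(0,T)}\lesssim\mathcal B$. Thus $A$ is bounded by $C\mathcal B$ in $H^1(\cM_T\cap\{r\leq5R\})$. Finally, \eqref{EqLE} applied to $\chi_{2R}A$ gives $\|r^{-\frac34}\pa A\|\lesssim\mathcal B$.
\end{proof}

\section{The top order estimate}\label{SHi}

\begin{prop}[Top order estimate]\label{PropHi}
Let $s$ be large enough. For every $\kappa>0$, there exists $C_\kappa$ such that, for all sufficiently small $\delta$ (depending on $\kappa$),
\[
 \|\pa^{\leq s}f\|_{L^2(\cM_T\cap\{r\leq R_0\})}\leq\kappa\,\cN_s+C_\kappa(\cI+\cN_{s-1}).
\]
\end{prop}

We use pseudodifferential operators in $x\in\R^3$, with $t$ as a parameter. Write $S^{m,l}$ for the symbols with $|\pa_{t,x}^\alpha\pa_\xi^\gamma q|\lesssim\la x\ra^l\la\xi\ra^{m-|\gamma|}$, and $q^\w$ for the Weyl quantization \cite[Chapter~18]{Hor}. The remainder after $k$ terms in the expansion of $q_1^\w q_2^\w$ has the order and weight of the products $(\pa_\xi^\alpha\pa_x^\gamma q_1)(\pa_x^\alpha\pa_\xi^\gamma q_2)$ with $|\alpha|+|\gamma|=k$. For scalar symbols, the odd terms cancel in anticommutators, and the even terms cancel in commutators. Homogeneous symbols are understood to be cut off in $|\xi|\leq1$, and pointwise statements about them refer to $|\xi|\geq1$.

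All operators in the symbolic arguments below have orders and weights in a bounded range that is independent of $s$. These arguments therefore involve a number of symbol seminorms which is \emph{independent of $s$}. For large $s$, these seminorms are controlled by \eqref{EqPw}. Membership in $S^{m,l}$, and the notation $\mathcal O(\delta)$ for symbols, refer to these finitely many seminorms. We fix radii $M<r_1<r_2<r_3<r_4<r_+$.

\subsection{Null-geodesic dynamics of Kerr}

Put $G^{\mu\nu}=b^{\mu\nu}/b^{00}$, and define
\[
 \beta=G^{0j}\xi_j,\qquad \mu=(\beta^2-G^{jk}\xi_j\xi_k)^{1/2},\qquad \lambda=\beta+\mu,\qquad \sfH=\pa_t+\{\lambda,\cdot\},
\]
where $\{p,q\}=\pa_\xi p\cdot\pa_xq-\pa_xp\cdot\pa_\xi q$. A subscript $0$ denotes the same objects for $g$ in place of $b$. Thus $\sfH_0$ generates the null-geodesic flow of Kerr, parameterized by $t$, and $\lambda_0$ is the conserved energy. On the cosphere bundle over $\{r\geq M\}$, this flow has the following properties. They go back to \cite{WZ,Vasy,DyAsy}; complete proofs are in \cite[Lemmas~4.7, 4.9, 4.14, 4.18 and Propositions~4.19, 4.21]{HintzII}.

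\begin{enumerate}
\item[(D1)] \textit{Horizon.} The half $\cR$ of the conormal bundle of $\{r=r_+\}$ on which $\lambda_0=0$ is invariant, and $\sfH_0\log|\xi|<0$ on $\cR$. Near $\cR$, there is a smooth function $\mathfrak q\geq0$, vanishing exactly on $\cR$, with $\sfH_0\mathfrak q\gtrsim\mathfrak q$. Moreover, $\sfH_0r<0$ for $r<r_+$.
\item[(D2)] \textit{Trapping.} The trapped set $\Gamma$ is a compact invariant manifold over $\{r>r_+\}$, and $\lambda_0>0$ on $\Gamma$. Let $\Gamma^u$ be the set of points whose backward orbits tend to $\Gamma$. Near $\Gamma$, there are smooth functions $y_u,y_s$ with $\Gamma=\{y_u=y_s=0\}$, $\Gamma^u=\{y_u=0\}$, and
\[
 \sfH_0y_u=-\nu_uy_u,\qquad \sfH_0y_s=\nu_sy_s,\qquad \{y_u,y_s\}>0.
\]
Here $\nu_u,\nu_s\geq2\nu$ for a constant $\nu>0$.
\item[(D3)] \textit{Normal hyperbolicity.} The differential of the time $-t$ flow on $T_\Gamma\Gamma^u$ is $\mathcal O(e^{\eps t})$ as $t\to\infty$, for every $\eps>0$.
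\item[(D4)] \textit{Global dynamics.} Every backward orbit tends to $\Gamma$, or tends to $\cR$, or satisfies $r\to\infty$ and $\vartheta:=\frac{x\cdot\xi}{|x||\xi|}\to-1$.
\end{enumerate}

We shall twice use Lyapunov's averaging argument. Suppose that the solutions $Y(t)$ of a smooth linear system along the orbits in $\Gamma$ grow uniformly subexponentially. Given $\eps>0$, take $L$ large and put $|Y(0)|_\eps^2=\int_0^Le^{-2\eps t}|Y(t)|^2\dd t$. This is a smooth fiber norm, and
\begin{equation}\label{EqLyap}
 \tfrac{\dd}{\dd t}|Y(t)|_\eps^2=2\eps|Y(t)|_\eps^2+e^{-2\eps L}|Y(t+L)|^2-|Y(t)|^2\leq2\eps|Y(t)|_\eps^2.
\end{equation}

\subsection{Reduction to a first order equation}

Let $\chi_1(r)$ vanish near $r\leq M$ and equal $1$ near $r\geq r_1$. Let $\chi_2(r)$ vanish near $r\leq r_1$ and equal $1$ for $r\geq r_2$. We extend all coefficients from $\supp\chi_1$ to $\R^3$, keeping $\mu$ elliptic.

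\begin{lemma}[Half-wave reduction]\label{LemmaHalf}
If $s$ is large enough, there exist $\C^6$-valued functions $v,h$ on $[0,T]\times\R^3$ with
\begin{equation}\label{Eqv}
 (\pa_t+i\lambda^\w)v=c^\w v+h,\qquad c\in S^{0,-2},
\end{equation}
which have the following properties when $\delta$ is small.
\begin{enumerate}
\item The Hermitian part of $c$ satisfies $\Re c\leq-1$ and $\Re c\leq\nu/20$ on fixed neighborhoods of $\cR$ and $\Gamma$, respectively.
\item For $j=0,1$, we have $\cE_j\lesssim\cI+\cN_{s-1+j}$, where
\[
 \cE_j:=\|v(0)\|_{H^j}+\|\la x\ra^{-\frac34}v\|_{L^2H^{j-1}}+\|\la x\ra^{\frac34}h\|_{L^2H^{j-1}}+\|\la x\ra^{\frac34}\chi_2h\|_{L^2H^j}.
\]
\item If $\psi\in\mathcal C_c^\infty(\{r>r_2\})$ equals $1$ near $\{r_3\leq r\leq R_0\}$, then
\[
 \|\pa^{\leq s}f\|_{L^2(\cM_T\cap\{r_3\leq r\leq R_0\})}\lesssim\|\psi v\|+\cN_{s-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\pfstep{Step 1. Commutation.} Write $\nabla_\mu=\pa_\mu+\Upsilon_\mu$ on 2-forms, and let $u=\chi_1|g^{00}|^{1/2}|\det g|^{1/4}f$. Divide \eqref{EqWave} by $b^{00}$. In $r\geq r_1$, the quantity
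\[
 G^{\mu\nu}\pa_\mu\pa_\nu u+(\pa_\mu G_0^{\mu\nu}+2G_0^{\mu\nu}\Upsilon_\mu)\pa_\nu u
\]
then has the same form as the right hand side of \eqref{EqWave}. Put $\Lambda=1-\Delta_x$ and $U=\Lambda^nu$. Apply $\Lambda^n$, and keep on the left all terms with more than $2n$ derivatives on a single factor. By the Leibniz rule,
\begin{equation}\label{EqU}
 \pa_\mu(G^{\mu\nu}\pa_\nu U)+2A^\mu\pa_\mu U=W,\qquad A^\mu=G_0^{\mu\nu}\Upsilon_\nu+A_1^\mu-n(\pa_kG^{\mu\nu})\pa_k\pa_\nu\Lambda^{-1}.
\end{equation}
Since $G^{00}=1$, the last term contains at most one time derivative of $U$; we place it in $\pa_\mu$, so that $A^\mu$ is a spatial operator with symbol in $S^{0,-2}$. The matrix $A_1^\mu=\mathcal O(\delta\la x\ra^{-2})$ depends on $f$ only through $\pa^{\leq1}f$. As in \eqref{EqComm},
\[
 |\pa_x^{\leq j}W|\lesssim r^{-2}|\pa^{\leq2n+j}f|\quad\text{for }r\geq r_1,\ j=0,1.
\]
Derivatives of $\chi_1$ produce further terms in $W$. These are supported in $r<r_1$, and they are bounded in $L^2H^{j-1}$ by $C\cN_{2n+j}$.

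\pfstep{Step 2. Diagonalization.} Modify $\mu$ in $|\xi|\leq\frac14$ to make it smooth, positive, and even in $\xi$. Let $\chi(\xi)$ be even, equal to $0$ for $|\xi|\leq\frac12$, and equal to $1$ for $|\xi|\geq1$. Put $\mathcal D=\pa_t+i\beta^\w$ and
\[
 v_\pm=\chi(D_x)(\mathcal D\mp i\mu^\w)U.
\]
Since $U$ is real, $v_-=\overline{v_+}$. All derivatives of $G$ are $\mathcal O(\la x\ra^{-2})$. Hence, after composition with $\chi(D_x)$ and modulo spatial operators with symbols in $S^{0,-2}$,
\[
 (\mathcal D\pm i\mu^\w)(\mathcal D\mp i\mu^\w)\equiv\pa_\mu G^{\mu\nu}\pa_\nu\mp i(\sfH\mu)^\w.
\]
In the first order terms we substitute $U\equiv(\frac i{2\mu})^\w(v_+-v_-)$ and $\mathcal DU\equiv\frac12(v_++v_-)$. This gives
\[
 \bigl(\pa_t+i(\beta\pm\mu)^\w\bigr)v_\pm=c_\pm^\w v_\pm+e_\pm^\w v_\mp+h_\pm,\qquad c_\pm,e_\pm\in S^{0,-2}.
\]
Here $h_\pm$ is a sum of operators with symbols in $S^{0,0}$, $S^{0,-2}$, and $S^{-1,-2}$, applied to $W$, $U$, and $\pa_tU$, respectively. With $\zeta=(-\lambda,\xi)$, we have $c_+=\mu^{-1}A^\nu\zeta_\nu+\frac12\sfH\log\mu$, where $A^\nu$ now denotes the principal symbol. Since $G^{\nu\alpha}\zeta_\alpha=-\mu\,\sfH x^\nu$ (with $x^0=t$) and $(\pa_kG)(\zeta,\zeta)=-2\mu\,\pa_k\lambda$, we obtain
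\begin{equation}\label{Eqc}
 c_+=c_{+,0}+\mathcal O(\delta),\qquad c_{+,0}=-(\sfH_0x^\nu)\Upsilon_\nu+\tfrac12\sfH_0\log\mu_0+2n\,\sfH_0\log|\xi|.
\end{equation}
Following \cite{Taylor}, set $v_1=v_++k^\w v_-$ with $k=ie_+/(2\mu)\in S^{-1,-2}$. This removes the coupling: $(\pa_t+i\lambda^\w)v_1-c_+^\w v_1$ is of the same form as $h_\pm$.

\pfstep{Step 3. The subprincipal term.} By (D1), we have $\Re c_{+,0}\leq-2$ on $\cR$ once $n$ is large.

On $\Gamma$, the functions $\mu_0$ and $|\xi|$ are comparable to the conserved quantity $\lambda_0$. So by \eqref{Eqc}, the solutions of $\dot Y=c_{+,0}Y$ are parallel 2-forms along a trapped null-geodesic, up to bounded scalar factors. Parallel transport along such a geodesic grows at most polynomially. Indeed, its affine tangent $l$ is parallel, and the size of $l$ is comparable to the energy. Complete $l$ to a null frame $l,e_1,e_2,\underline l$, with $e_1,e_2$ orthonormal, tangent to the level sets of $t$, and parallel modulo $l$. This frame is uniformly bounded, and in it the connection matrix is bounded and strictly triangular.

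Thus \eqref{EqLyap} provides a positive definite matrix $S$ on $\Gamma$ with $\Re\bigl((\sfH_0S+Sc_{+,0})S^{-1}\bigr)\leq\nu/40$. Extend $S$ to a positive definite symbol of order $0$ which equals $I$ outside a small neighborhood of $\Gamma$. Then $v=S^\w v_1$ solves \eqref{Eqv} with $c=(\sfH S+Sc_+)S^{-1}$, and part (1) holds.

Part (2) follows from the bounds on $W$ and pseudolocality. For part (3), ellipticity and $v_-=\overline{v_+}$ bound $\pa U$ locally by $\|\psi v\|+\cN_{s-1}$. Interior elliptic estimates for $\Lambda^n$ then bound $\pa_x^{\leq2n}\pa f$. Higher time derivatives are recovered inductively from \eqref{EqComm}.
\end{proof}

\subsection{Propagation estimates}

For a real scalar symbol $q\in S^{j,0}$, equation \eqref{Eqv} gives
\begin{equation}\label{EqQv}
 (\pa_t+i\lambda^\w)q^\w v=(\sfH q)^\w v+c^\w q^\w v+q^\w h+\tilde r^\w v,\qquad \tilde r\in S^{j-1,-2},
\end{equation}
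provided that $\pa_x^\alpha q\in S^{j,-|\alpha|}$.

\begin{lemma}[Escape functions]\label{LemmaEsc}
Let $j\in\{0,1\}$. Let $q$ and finitely many $q_i$ be real symbols of order $j$, supported over a fixed compact subset of $\{r>r_2\}$. Let $\gamma\in\R$ and $\sigma>0$. Suppose that $\Re c\leq\gamma$ on a fixed neighborhood of $\supp q$, and that
\begin{equation}\label{EqEsc}
 \sfH(q^2)+(2\gamma+3\sigma)q^2\leq\sum q_i^2.
\end{equation}
Then $\sigma\|q^\w v\|^2\leq\sum\|q_i^\w v\|^2+C\cE_j^2$.
\end{lemma}

\begin{proof}
Take twice the real part of the pairing of \eqref{EqQv} with $q^\w v$, and integrate over $[0,T]$. The boundary term at $t=T$ is nonnegative. Modulo $\mathcal O(\cE_j^2)$, the first term on the right contributes $\int\la(\sfH(q^2))^\w v,v\ra\,\dd t$, and $\int\la(q^2)^\w v,v\ra\,\dd t=\|q^\w v\|^2$; likewise for the $q_i$. Apply the Fefferman--Phong inequality \cite[Corollary~18.6.11]{Hor} to \eqref{EqEsc}. It gains two orders, so its error is $\mathcal O(\cE_j^2)$ as well. By G\aa rding's inequality, the term involving $c$ contributes at most $(2\gamma+\sigma)\|q^\w v\|^2+C\cE_j^2$. The last two terms contribute at most $\sigma\|q^\w v\|^2+C\cE_j^2$.
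\end{proof}

\begin{lemma}[Estimates away from trapping]\label{LemmaProp}
Let $e$ be a smooth function on the cosphere bundle, with compact support over $\{r>r_2\}$. For sufficiently small $\delta$, the following hold.
\begin{enumerate}
\item If $\supp e\cap\Gamma^u=\emptyset$, then $\|(|\xi|^je)^\w v\|\lesssim\cE_j$ for $j=0,1$.
\item If $e_0$ is another such function, and $e_0\neq0$ on $\Gamma$, then $\|e^\w v\|\lesssim\|e_0^\w v\|+\cE_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (D4), compactness, and elliptic estimates, it suffices to prove an estimate near $\cR$, an estimate in the distant incoming region, and an estimate for propagation along orbits.

\pfstep{The horizon.} This is the red-shift, or radial source, estimate of \cite{Vasy}. Take $q=|\xi|^j\chi(\mathfrak q)$, where $\chi$ is nonincreasing, equal to $1$ near $0$, and of small support. For small $\delta$, (D1) gives $\sfH(q^2)\leq0$. Lemma~\ref{LemmaEsc}, with $\gamma=-1$ and $\sigma=\frac12$, gives $\|q^\w v\|\lesssim\cE_j$.

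\pfstep{The incoming region.} We use an escape function of the type introduced in \cite{Doi},
\[
 q=|\xi|^j\chi_-(\vartheta)\chi_R(r)(1-r^{-1/2})^{1/2}.
\]
Here $\chi_-$ is nonincreasing, equal to $1$ for $\vartheta\leq-\frac34$, and equal to $0$ for $\vartheta\geq-\frac12$. We arrange that $\sqrt{-\chi_-\chi_-'}$ and $\sqrt{\chi_R\chi_R'}$ are smooth. We have
\[
 \sfH r=\vartheta+\mathcal O(r^{-1}),\qquad \sfH\vartheta=r^{-1}(1-\vartheta^2)+\mathcal O(r^{-2}),\qquad \sfH\log|\xi|=\mathcal O(r^{-2}),
\]
with errors in the corresponding classes $S^{0,l}$. For large $R$, it follows that
\[
 \sfH(q^2)=-\tfrac16(r^{-3/4}q)^2-p_0^2-p_1^2-p_2^2\quad\bmod S^{-\infty,-2}.
\]
The symbol $p_0\in S^{j,-3/4}$ comes from $|\xi|^{2j}(1-r^{-1/2})$. The symbol $p_1\in S^{j,-1/2}$ comes from $\chi_-$, and $\pa_xp_1\in S^{j,-3/2}$. The symbol $p_2$ comes from $\chi_R$ and has compact support in $x$. For each of these squares, the quantization of the square and the square of the quantization differ by a symbol in $S^{2j-2,-3/2}$. The same holds for $(\sfH(q^2))^\w$ and the anticommutator of $(\sfH q)^\w$ with $q^\w$. Pairing \eqref{EqQv} with $q^\w v$ therefore gives
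\[
 \tfrac17\|\la x\ra^{-\frac34}q^\w v\|^2\leq C\|\la x\ra^{-1}q^\w v\|^2+C_R\cE_j^2,
\]
where $C$ comes from $c$ and is independent of $R$. As $q$ is supported in $r\geq R$, the first term on the right is at most $CR^{-1/2}\|\la x\ra^{-\frac34}q^\w v\|^2+C_R\cE_j^2$. It is absorbed for large $R$.

\pfstep{Propagation.} Consider a segment of length $L$ of an $\sfH_0$-orbit over $\{r>r_2\}$ which does not lie in $\Gamma\cup\cR$. By (D4), it is embedded. Choose coordinates $(y_1,y')$ on the cosphere bundle in which the segment is $[0,L]\times\{0\}$ and $\sfH_0=\pa_t+\pa_{y_1}$. For small $\eps>0$, set
\[
 q=|\xi|^j\chi_+(y_1/\eps)\exp(-\digamma/\tau_+),\qquad \tau=L+\eps-y_1-\eps^{-2}|y'|^2.
\]
Here $\tau_+=\max(\tau,0)$, and $\chi_+$ equals $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$. For small $\delta$, we have $\sfH\tau\leq-\frac12$ on $\supp q$. For large $\digamma$, the inequality \eqref{EqEsc} then holds with $\gamma=\sup|c|$, $\sigma=1$, and a single $q_1$ supported near the initial point. So an estimate at the initial point implies one at the final point. Finally, backward orbits remain in $r>r_2$ by (D1).
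\end{proof}

\subsection{Estimate at the trapped set}

The next lemma is a form of the graph transform \cite{HPS,HintzTrap} for perturbations which are small but need not decay.

\begin{lemma}[An invariant unstable manifold]\label{LemmaGraph}
For small $\delta$, there is a function $\phi_u$ on the product of $[0,T]$ with a fixed neighborhood of $\Gamma$ such that
\[
 \phi_u=y_u+\mathcal O(\delta),\qquad \sfH\phi_u=-\tilde\nu\phi_u,\qquad \tilde\nu\geq\nu.
\]
The bounds on $\phi_u$ and $\tilde\nu$ are independent of $T$.
\end{lemma}

\begin{proof}
Let $k_0$ be the number of derivatives required. Use coordinates $y=y_u$ and $z=(y_s,p)\in\mathcal Z:=[-\rho_0,\rho_0]\times\Gamma$ near $\Gamma$. Then
\[
 \sfH=\pa_t+\alpha\,\pa_y+V\cdot\pa_z,\qquad \alpha=-\nu_uy+\mathcal O(\delta),\qquad V=V_0(y,z)+\mathcal O(\delta).
\]
Apply \eqref{EqLyap} to the backward flow in (D3). For small $\rho_0$, we obtain a Riemannian metric on $\mathcal Z$ for which the symmetric part of $\nabla V_0(0,\cdot)$ is at least $-\nu/k_0$. The graph $y=\varsigma(t,z)$ is invariant if
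\[
 \pa_t\varsigma+V(t,\varsigma,z)\cdot\pa_z\varsigma=\alpha(t,\varsigma,z),\qquad \varsigma|_{t=0}=0.
\]
While $\varsigma$ and $\delta$ are small, $V$ points strictly outward at $\pa\mathcal Z$. So no boundary condition is needed, and each backward characteristic reaches $t=0$. Differentiate the equation $k\leq k_0$ times. As long as $\|\varsigma\|_{\mathcal C^{k_0}}\leq\sqrt\delta$, we find along characteristics
\[
 \tfrac{\dd}{\dd t}|\nabla^k\varsigma|\leq\Bigl(-2\nu+\frac{k\nu}{k_0}\Bigr)|\nabla^k\varsigma|+C\sum_{i<k}|\nabla^i\varsigma|+C\delta,
\]
the terms quadratic in $\varsigma$ being included in $C\delta$. Induction on $k$ gives $\|\varsigma\|_{\mathcal C^{k_0}}\leq C'\delta$. For small $\delta$ this improves the assumed bound, so $\varsigma$ exists on $[0,T]$. Time derivatives are bounded using the equation.

Put $\phi_u=y-\varsigma$. Then $\sfH\phi_u$ vanishes on $\{\phi_u=0\}$ and equals $-\nu_uy+\mathcal O(\delta)$. Hence $\sfH\phi_u=-(\nu_u+\mathcal O(\delta))\phi_u$.
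\end{proof}

\begin{lemma}[Trapping estimate]\label{LemmaTrap}
There exist $e_0$, equal to $1$ near $\Gamma$, and $C$ such that for all small $\kappa>0$, and all $\delta$ sufficiently small depending on $\kappa$,
\[
 \|e_0^\w v\|^2\leq C\kappa^{1/2}\cE_1^2+C_\kappa\cE_0^2.
\]
\end{lemma}

\begin{proof}
We use cutoffs $e_i=\chi(y_u/\rho_i')\chi(y_s/\rho_i')$, $i=0,1$, where $\chi$ is an even bump function that is nonincreasing on $[0,\infty)$. We choose the $\rho_i'$ small, with $e_1=1$ near $\supp e_0$. For small $\delta$, the $\sfH$-derivative of the factor involving $y_s$ is nonpositive. The derivative of the other factor is supported in $y_u\neq0$. Thus
\begin{equation}\label{EqCut}
 \sfH(e_i^2)\leq e^2,
\end{equation}
for a fixed $e$ to which Lemma~\ref{LemmaProp}(1) applies. Throughout, we use Lemma~\ref{LemmaEsc} with $\gamma=\nu/20$ and $\sigma=\nu/10$.

\pfstep{Step 1. Gain of one derivative off the unstable manifold.} Let $q_u=e_1\lambda_0\phi_u$, which has order $1$. Since $\sfH\log\lambda_0=\mathcal O(\delta)$, Lemma~\ref{LemmaGraph} and \eqref{EqCut} give $\sfH(q_u^2)\leq-\nu q_u^2+C|\xi|^2e^2$. Hence
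\begin{equation}\label{EqT1}
 \|q_u^\w v\|\lesssim\cE_1.
\end{equation}

\pfstep{Step 2. Non-concentration.} Put $p=e_0\kappa(y_s^2+\kappa^2)^{-1/2}$ and $m=e_0^2\arctan(y_s/\kappa)$. On $\supp e_0$, we have $\{q_u,y_s\}\geq c_1>0$ by (D2). Therefore
\[
 \{q_u,m\}\geq c_1\kappa^{-1}p^2-Ce_1^2,\qquad m^2\leq4e_1^2,
\]
with $C$ independent of $\kappa$. The operator $i[q_u^\w,m^\w]-\{q_u,m\}^\w$ has order $-2$. Applying the Fefferman--Phong inequality to both symbol inequalities, we get
\begin{align*}
 c_1\kappa^{-1}\|p^\w v\|^2&\leq2\|q_u^\w v\|\,\|m^\w v\|+C\|e_1^\w v\|^2+C_\kappa\cE_0^2,\\
 \|m^\w v\|^2&\leq4\|e_1^\w v\|^2+C_\kappa\cE_0^2.
\end{align*}
By the definition of $\cE_1$, we have $\|e_1^\w v\|\lesssim\cE_1$. So \eqref{EqT1} implies
\begin{equation}\label{EqT2}
 \|p^\w v\|^2\leq C\kappa\,\cE_1^2+C_\kappa\cE_0^2.
\end{equation}

\pfstep{Step 3. Escape along the unstable manifold.} Let $q^2=e_0^2(y_s^2+\kappa^2)^{-1/4}$. Here the Kerr function $y_s$ suffices: from $\sfH y_s=\nu_sy_s+\mathcal O(\delta)$, we get
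\[
 \sfH\log(y_s^2+\kappa^2)^{-1/4}\leq-\frac\nu2+\frac\nu2\,\frac{\kappa^2}{y_s^2+\kappa^2}+\frac{C\delta}\kappa.
\]
For $\delta\ll\kappa$, this and \eqref{EqCut} give
\[
 \sfH(q^2)+\tfrac25\nu q^2\leq\tfrac12\nu\kappa^{-1/2}p^2+C_\kappa e^2.
\]
Lemma~\ref{LemmaEsc} with $j=0$ yields $\|q^\w v\|^2\leq5\kappa^{-1/2}\|p^\w v\|^2+C_\kappa\cE_0^2$. Since $e_0^2\leq q^2$, we have $\|e_0^\w v\|^2\leq\|q^\w v\|^2+C_\kappa\cE_0^2$. The claim now follows from \eqref{EqT2}.
\end{proof}

\subsection{Proof of Proposition~\ref{PropHi}}

Combine Lemma~\ref{LemmaTrap}, Lemma~\ref{LemmaProp}(2) with $e=\psi$, and Lemma~\ref{LemmaHalf}(2)--(3). We obtain
\begin{equation}\label{EqMid}
 \|\pa^{\leq s}f\|_{L^2(\cM_T\cap\{r_3\leq r\leq R_0\})}\leq C\kappa^{1/4}\cN_s+C_\kappa(\cI+\cN_{s-1}),
\end{equation}
with $C$ independent of $\kappa$.

On $\{M\leq r\leq r_4\}$, the differential $\dd r$ is uniformly timelike for $b$, and $r$ decreases to the future. Use as a multiplier the future-directed normal of the level sets of $r$, times $e^{2\digamma r}$. The boundary terms at $t=T$ and $r=M$ are nonnegative. For large $\digamma$, and for $u$ supported in $r<r_4$, this gives
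\[
 \digamma\|e^{\digamma r}\pa u\|\leq C\|e^{\digamma r}b^{\mu\nu}\pa_\mu\pa_\nu u\|+C_\digamma\|\pa u(0)\|_{L^2}.
\]
Apply this to $u=\chi(r)\pa^\alpha f$, $|\alpha|\leq s-1$, where $\chi=1$ for $r\leq r_3$, and use \eqref{EqComm}. For fixed large $\digamma$, the top order source terms in $r\leq r_3$ are absorbed. Those in $r_3\leq r\leq r_4$ are bounded by \eqref{EqMid}. Thus \eqref{EqMid} holds on all of $\{r\leq R_0\}$, and it remains to rename $\kappa$. \qed

\section{Proof of Theorem~\ref{ThmMain}}\label{SPf}

Fix an odd $s$ so large that the results of \S\S\ref{SFar}--\ref{SHi} hold. Under the assumptions of \S\ref{SsSetup}, Propositions~\ref{PropFar} and~\ref{PropHi} give
\[
 \cX\leq C\kappa\,\cN_s+C_\kappa(\cI+\cN_{s-1}).
\]
Since $\cN_s\lesssim\cX$, we can fix $\kappa$ so that the first term is absorbed. The interpolation inequality $\cN_{s-1}\leq\kappa'\cN_s+C_{\kappa'}\cN_0$ holds for all $\kappa'>0$, uniformly in $T\geq1$, as one sees by summing over cells of unit size. Hence $\cX\lesssim\cI+\cN_0$. By Proposition~\ref{PropLo}, we get $\cX\lesssim\cI+\delta^2\cX$. We can therefore fix $\delta>0$ and $C_0$, independent of $T$, such that
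\begin{equation}\label{EqBoot}
 |Q|+\cX\leq\delta\quad\Longrightarrow\quad\cX\leq C_0\cI.
\end{equation}

Let now $\|F_0\|_{s+2}\leq\eps$. Then $|Q|\lesssim\eps$, so $F_Q$ is defined, and $\eps_1:=\|F_0-F_Q\|_{s+2}\lesssim\eps$. The pullbacks to $\Sigma$ of $F_0-F_Q$ and $*(K(F_0)-K(F_Q))$ are closed and have period zero. Extend their primitives across $r_+$. This produces data for \eqref{EqForced} on $\{r\geq M\}$ which satisfy the constraints. Expressing time derivatives through the equation, we have $\cI\lesssim\eps_1$.

By the local theory of \S\ref{SSys}, the solution exists for $T=1$, with $\cX\lesssim\eps$. The quantity $\cX$ is continuous in $T$, and it controls the $\mathcal C^1$-norm of $f$. For small $\eps$, the implication \eqref{EqBoot} thus shows that the solution is global, with $\cX\lesssim\eps_1$ for all $T$. Its restriction to $r\geq r_+$ solves \eqref{EqMBI} and satisfies \eqref{EqMain}. Uniqueness was shown in \S\ref{SSys}.

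Finally, the function $t\mapsto\|r^{-\frac34}\pa^{\leq s-1}f(t)\|_{L^2}^2$ and its derivative are integrable, so this function tends to $0$. By Sobolev embedding, $\pa^{\leq s-4}f(t)\to0$ uniformly on bounded sets. In view of \eqref{EqPw}, the convergence is uniform on $\{r\geq r_+\}$. \qed

\end{document}
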